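\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[thm]{\hspace{-.34em}}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newenvironment{abst}{\begin{center}\begin{minipage}{12.5cm}\small{\sc Abstract}:\ }{\end{minipage}\end{center}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\hl}{\mathfrak{l}}
\newcommand{\Eis}{\mathsf{E}}
\newcommand{\Ann}{\mathbf{A}}
\newcommand{\Di}{\mathbf{D}}
\newcommand{\Ci}{\mathbf{C}}
\newcommand{\brho}{\boldsymbol{\rho}}
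\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title{$p$-adic families of modular forms of infinite slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction.}

\subsection*{Purpose of this paper.}

Modular eigenforms move $p$-adically with their weight. This was seen first for Eisenstein series, then by H.~Hida for ordinary forms \cite{Hi}, and by R.~Coleman for all forms of finite slope \cite{Co}. The resulting families make up the eigencurve \cite{CM}. These constructions rest on the spectral theory of $U_p$, and they do not see its kernel.

Part of the kernel consists of twists of forms of finite slope, and one can twist the families as well. The rest consists of the forms that are \emph{supercuspidal} at $p$. Among these, the only ones known to move in a family were the forms with complex multiplication. Hence the question:

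\begin{quote}
\emph{Does a form of infinite slope, in particular a supercuspidal form without complex multiplication, lie in a $p$-adic analytic family of eigenforms of varying weight?}
\end{quote}

It is recorded as open in the introduction of \cite{Con}, even in the weak sense of a sequence of congruent forms. The known results point mostly to a negative answer. Coleman and W.~Stein \cite{CS} showed that certain twists are limits of forms of finite slope, and that some forms of infinite slope are not. H.~Diao and R.~Liu \cite{DL} proved that the eigencurve is proper, so that infinite slope is never reached by moving along it. A.~Conti \cite{Con} proved, for $p>3$ and under mild residual hypotheses, that a supercuspidal family has complex multiplication as soon as one also asks it to interpolate an eigenvalue of the Frobenius of $D_{\mathrm{pst}}$.

We show that the answer is positive.

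\begin{quote}
\emph{Let $p$ be odd. Let $f$ be a newform of weight $k\geq 2$ which is supercuspidal at $p$, and whose Galois representation is not induced on a decomposition group at $p$. Then $f$ lies in an analytic family, parametrized by a disk of weights, whose member in every weight $k'\geq k$ congruent to $k$ modulo $4p^M$ is a classical newform. These newforms have no complex multiplication. They have the same level as $f$ and the same supercuspidal component at $p$.}
\end{quote}

The same holds for every newform of weight $\geq 3$ which is Steinberg at $p$. This gives analytic families consisting, in classical weights, of $p$-new forms, whereas a small Coleman family contains at most one. Along such a family the $\LL$-invariant becomes analytic once a multiple of a harmonic number is added to it.

The reason is local. Take a two-dimensional de Rham representation, keep its Weil--Deligne representation and its Hodge line, and move its weights from $\{0,h\}$ to $\{-m,h+m\}$. We prove that in the supercuspidal case the result depends analytically on $m$. On Kisin's disk this operation modifies a vector bundle, to order $m$, at finitely many points. To find a basis of the modified bundle is a problem of Pad\'e approximation. We reduce it to the functions $\log t$ and $t^\alpha$, for which it is solved by Legendre functions of degree $n+m$, and these are analytic in their degree away from the points in question.

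\subsection*{Contents of this paper.}

Section 1 states the results. Section 2 collects what is needed about Legendre functions. Section 3 reduces the variation of a Galois representation to that of one matrix on one circle, and Section 4 computes this matrix. Section 5 completes the proof of the local theorem. Section 6 deduces the global theorems and gives an example.

Several ingredients have precedents. The change of weights was studied for $(\varphi,\Gamma)$-modules by P.~Colmez \cite{Cz} and Y.~Ding \cite{Di}. Local constancy in the weight, for crystalline representations of fixed slope, is due to L.~Berger \cite{Be}. Explicit Kisin modules were used to compare representations of the same weight by J.~Bergdall, B.~Levin and T.~Liu \cite{BL,BLL}. The approximation argument of \ref{criterion} is of the kind used for the openness of the \'etale locus in \cite{KL}. Harmonic numbers accompany the $\LL$-invariant in the reductions modulo $p$ computed in \cite{BM,CGY}, and congruences between $p$-new forms of the same weight are the subject of \cite{CG}. To cut a global deformation space by a local family is an idea of M.~Kisin \cite{Ki03}.

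\section{The results.}

\begin{abst}
We define the change of weights, state that it is analytic, and state the consequences for modular forms.
\end{abst}

\subsection{Over $\Q_p$.}

\begin{para}
Throughout, $p$ is an odd prime and $|p|=1/p$. We write $G=\Gal(\overline{\Q}_p/\Q_p)$. The coefficient field $E\subset\overline{\Q}_p$ is a finite extension of $\Q_p$, which we enlarge finitely many times without notice. Fontaine's functors are covariant. The \emph{weights} of a de Rham representation are the jumps of the filtration on $D_{\mathrm{dR}}$; thus $\Q_p(-1)$ has weight $1$. We put $H_n=1+\frac12+\dots+\frac1n$ and $H_0=0$.

Let $V$ be a two-dimensional de Rham $E$-representation of $G$, with weights $\{0,h\}$, $h\geq1$. Its \emph{Hodge line} is $\mathrm{Fil}^hD_{\mathrm{dR}}(V)$. We call $V$ \emph{supercuspidal} if its Weil--Deligne representation is absolutely irreducible, and \emph{special} if the monodromy operator $N$ is non-zero.

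We call $V$ \emph{large} if the Zariski closure of its image contains $SL_2$. Since the weights are distinct, the identity component of this closure is not scalar. Hence $V$ is large if and only if, over $\overline{\Q}_p$, it is irreducible and not induced from a character of a quadratic extension.
\end{para}

\begin{para}\label{change}
Assume that $V$ is supercuspidal or special, and set
\[ n=\lfloor (h-1)/2\rfloor. \]
By a \emph{parameter} we mean a pair $(m,c)$, where $m\geq0$ is an even integer and $c\in E$. We also allow the infinitesimal parameter $(0,\varepsilon)$, with $\varepsilon^2=0$; for this one, scalars are extended to $E[\varepsilon]$.

Keep the $(\varphi,N,G)$-module $D_{\mathrm{pst}}(V)$. Put on $D_{\mathrm{dR}}(V)$ the filtration with jumps $\{-m,h+m\}$ and with the following Hodge line.

\begin{enumerate}
\item[(a)] \emph{$V$ is supercuspidal.} Fix a basis $d_1,d_2$ of $D_{\mathrm{dR}}(V)$, with $d_1$ on the Hodge line. The new line is spanned by $d_1+cd_2$.
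\item[(b)] \emph{$V$ is special.} Twisting by a character of finite order, we may assume that $V$ is semistable. Its module (formed with $\log p=0$) has a basis $e_1,e_2$ in which Frobenius is $\diag(p\beta,\beta)$ and $e_2=\pm Ne_1$. The sign is universal and is fixed in \ref{special}. By admissibility the Hodge line is spanned by a vector $e_1+\LL e_2$, and $\LL$ is the Fontaine--Mazur invariant, up to this sign. The new line is obtained on replacing $\LL$ by
\begin{equation}\label{Lmc}
 \LL_{m,c}=\LL+c-2\,\frac{p+1}{p-1}\,(H_{n+m}-H_n).
\end{equation}
\end{enumerate}

The determinant of the filtered module does not change. In case (a) there is no non-trivial sub-object. In case (b) the only one is $Ee_2$, with Hodge number $-m$ and Newton number $(h-1)/2$. So the new module is weakly admissible. By \cite{CF} it comes from a de Rham representation $V_{m,c}$, with
\[ V_{0,0}=V,\qquad \det V_{m,c}=\det V. \]
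This construction commutes with twists by characters of finite order. If $V$ is supercuspidal, or special with $h\geq2$, the same numbers show that $V_{m,c}$ is absolutely irreducible for $c\in E$. In particular a special $V$ with $h\geq2$ is large, because an induced de Rham representation has $N=0$.

The representation $V_{0,\varepsilon}$ is a de Rham extension of $V$ by itself. \emph{It is not split}: the endomorphisms of the $(\varphi,N,G)$-module are scalars, and scalars do not move the Hodge line.
\end{para}

\begin{thm}\label{local}
Let $V$ be large, and either supercuspidal or special. There exist an integer $M$ and a continuous two-dimensional pseudocharacter
\[ T:G\longrightarrow E\langle m/p^M,\,c/p^M\rangle \]
with determinant $\det V$, whose specialization is $\tr V_{m,c}$ at every parameter with $|m|,|c|\leq p^{-M}$, and at $(0,\varepsilon)$.
\end{thm}

\subsection{Over $\Q$.}

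For a newform $f=\sum a_j(f)q^j$ of weight $k\geq2$, with coefficients viewed in $\overline{\Q}_p$, let $\rho_f$ be its Galois representation. We normalize it so that a geometric Frobenius at a good prime $\ell$ has trace $a_\ell(f)$; its weights are then $\{0,k-1\}$. Let $\pi_{f,p}$ be the component at $p$ of the unitary automorphic representation of $f$.

\begin{thm}\label{global}
Let $f$ be a newform of weight $k\geq2$. Assume that one of the following holds:
\begin{enumerate}
\item[(a)] $\pi_{f,p}$ is supercuspidal, and $\rho_f|_G$ is not induced from a character;
\item[(b)] $\pi_{f,p}$ is a twist of the Steinberg representation, and $k\geq3$.
\end{enumerate}
Then there exist an integer $M$ and a continuous representation
\[ \brho:\Gal(\overline{\Q}/\Q)\longrightarrow GL_2\bigl(E\langle m/p^M\rangle\bigr) \]
with the following properties.
\begin{enumerate}
\item[(i)] For every integer $m\geq0$ divisible by $2p^M$, there is a newform $f_m$ of weight $k+2m$ such that $\brho_m(-m)\cong\rho_{f_m}$. One has $f_0=f$.
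\item[(ii)] The form $f_m$ has the level and the character of $f$, it has no complex multiplication, and $\pi_{f_m,p}\cong\pi_{f,p}$.
\item[(iii)] For every $j$ prime to $p$ there is $\mathbf a_j\in E\langle m/p^M\rangle$ such that $a_j(f_m)=j^m\mathbf a_j(m)$ for all these $m$.
\end{enumerate}
\end{thm}

The factor $j^m$ is analytic in $m$ when $m$ runs through the multiples of $(p-1)p^M$. In case (a) one has $a_p(f_m)=0$, so that the whole $q$-expansion is interpolated.

\begin{thm}\label{Linv}
In case (b), let $n=\lfloor (k-2)/2\rfloor$ and normalize $\LL$-invariants as in \ref{change}. For $M$ large, the function
\[ m\longmapsto \LL(f_m)+2\,\frac{p+1}{p-1}\,H_{n+m} \]
is the restriction of an element of $E\langle m/p^M\rangle$.
\end{thm}

\begin{rems}
(i) These families do not contradict \cite{Con}. The Frobenius eigenvalues on $D_{\mathrm{pst}}(\rho_{f_m})$ are $p^m$ times those of $f$, and $p^m$ is not an analytic function of $m$. For the same reason, if $f$ is Steinberg of finite slope, then $a_p(f_m)=p^ma_p(f)$, and the family does not come from the eigencurve.

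(ii) Twists of forms of finite slope, and forms with complex multiplication, lie in the families already known. For odd $p$ and weight $\geq2$, the only newforms not now known to lie in a family are therefore those without complex multiplication which are supercuspidal and locally induced at $p$. We prove nothing about them, nor about $p=2$.

(iii) For $p=3$, Theorems \ref{global} and \ref{Linv} use the last cases of the Fontaine--Mazur conjecture, which are in the preprint \cite{Zh}. Theorem \ref{local} does not.
\end{rems}

\section{Legendre functions.}

\begin{abst}
The Pad\'e approximants of $t^\alpha$ and $\log t$ at $t=1$ give bases of certain lattices. Away from $t=1$ they are $p$-adic analytic functions of their degree, up to explicit constants.
\end{abst}

\subsection{Formal properties.}

\begin{para}
Put $s=t-1$ and $z=1/(1-t)$. We treat two cases, and write $\nu\geq0$ for the degree.

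In the \emph{binomial case}, $\alpha\in\Q\setminus\Z$ and $y=t^\alpha\in1+s\Q[[s]]$. With $F$ the Gauss hypergeometric series, we set
\[ F_\nu^\pm(z)=F(-\nu,\nu+1;1\pm\alpha;z),\qquad
 \kappa_\nu=\frac{(1+\alpha)_\nu}{(1-\alpha)_\nu},\qquad
 P_\nu=F_\nu^-(z),\quad Q_\nu=\kappa_\nu F_\nu^+(z). \]

In the \emph{logarithmic case}, $y=\log t$, and we set
\[ F_\nu(z)=F(-\nu,\nu+1;1;z),\qquad
 F_\nu^*(z)=\sum_j\frac{(-\nu)_j(\nu+1)_j}{j!^2}\,H_j\,z^j, \]
\[ P_\nu=F_\nu(z),\qquad Q_\nu=2H_\nu F_\nu(z)-2F_\nu^*(z). \]

In both cases $P_\nu$ and $Q_\nu$ are polynomials in $z$ of degree at most $\nu$. We put
\[ B_\nu=\begin{pmatrix}P_\nu&P_{\nu+1}\\ Q_\nu&Q_{\nu+1}\end{pmatrix}. \]
The next lemma is classical; we include the proof to fix the constants.
\end{para}

\begin{lem}\label{pade}
\begin{enumerate}
\item[(i)] $Q_\nu-yP_\nu\in s^{\nu+1}\Q[[s]]$.
\item[(ii)] $\det B_\nu$ is a non-zero constant.
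\item[(iii)] In the binomial case,
\[ P_\nu=(-1)^\nu\kappa_\nu F_\nu^+(1-z),\qquad Q_\nu=(-1)^\nu F_\nu^-(1-z). \]
In the logarithmic case,
\[ P_\nu=(-1)^\nu F_\nu(1-z),\qquad Q_\nu=(-1)^\nu\bigl(-2H_\nu F_\nu(1-z)+2F_\nu^*(1-z)\bigr). \]
\end{enumerate}
\end{lem}

\begin{proof}
Begin with the binomial case. The hypergeometric equation with parameters $(-\nu,\nu+1;1-\alpha)$ has the solutions
\[ F_\nu^-(z),\qquad z^\alpha(1-z)^{-\alpha}F_\nu^+(z),\qquad F_\nu^+(1-z). \]
As $t=(z-1)/z$, it follows that $P_\nu$, $y^{-1}Q_\nu$ and $(-1)^\nu\kappa_\nu F_\nu^+(1-z)$ are solutions in $\Q((1/z))$. All three have the leading term
\[ (-1)^\nu\frac{(\nu+1)_\nu}{(1-\alpha)_\nu}\,z^\nu. \]
The exponents at $z=\infty$ are $-\nu$ and $\nu+1$. So the difference of two of these solutions vanishes to order $\nu+1$ there. This gives (i) and the formula for $P_\nu$ in (iii). Changing $\alpha$ into $-\alpha$ gives the formula for $Q_\nu$.

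The coefficients in these identities are rational functions of $\alpha$, regular at $0$. The logarithmic $P_\nu$ is the value of $P_\nu$ at $\alpha=0$. The logarithmic $Q_\nu$ is the derivative of $Q_\nu-P_\nu$ at $\alpha=0$. So (i) and (iii) in the logarithmic case follow by differentiation.

Finally, subtract $y$ times the first row of $B_\nu$ from the second. By (i), the polynomial $\det B_\nu$ has no pole at $z=\infty$, so it is constant. Its value at $z=0$ is $\kappa_{\nu+1}-\kappa_\nu=2\alpha\kappa_\nu/(\nu+1-\alpha)$ in the binomial case, and $2/(\nu+1)$ in the logarithmic case.
\end{proof}

\begin{para}
For integers $a,b$ with $a+b\geq0$, consider the lattice of column vectors
\[ \Lambda(a,b)=\{(f,g)\in E((s))^2\mid \ord f\geq-a,\ \ord(g-yf)\geq b\}
 =s^{-a}E[[s]]\binom1y+s^bE[[s]]^2. \]
Its determinant has order $b-a$. With $h$ and $n$ as in \ref{change}, put
\[ \Delta=s^{-n-1}\diag(1,s^{2n+2-h}). \]
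\end{para}

\begin{cor}\label{basis}
For every $m\geq0$, the columns of $B_{n+m}\Delta$ form a basis of $\Lambda(h+m,m)$.
\end{cor}

\begin{proof}
By \ref{pade}(i), the columns of $B_\nu$ lie in $\Lambda(\nu+1,\nu+1)$, and those of $B_\nu\diag(1,s)$ lie in $\Lambda(\nu,\nu+1)$. By \ref{pade}(ii) they are bases. Take $\nu=n+m$ and multiply by $s^{-n-1}$. Use the first basis if $h=2n+2$, and the second if $h=2n+1$.
\end{proof}

\subsection{Dependence on the degree.}

\begin{para}
For a Banach $E$-algebra $\mathcal B$, put $\mathcal B_M=\mathcal B\langle m/p^M,c/p^M\rangle$. Let $X_{m,c}$ be a function of the parameter, defined near $(0,0)$, with values in $\mathcal B$ (in $\mathcal B[\varepsilon]$ at the infinitesimal parameter). We call it \emph{analytic} if, for some $M$, it is the restriction of an element of $\mathcal B_M$ to the parameters with $|m|,|c|\leq p^{-M}$ and to $(0,\varepsilon)$. The same term is used for matrices.

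If an analytic function vanishes at $(0,0)$, its norm in $\mathcal B_M$ tends to $0$ as $M\to\infty$. In particular, an analytic matrix which is invertible at $(0,0)$ has an analytic inverse.
\end{para}

\begin{lem}\label{interp}
Fix an integer $\nu\geq0$ and an element $\xi\in\mathcal B$.
\begin{enumerate}
\item[(i)] If $|\xi|<1$, then $F_{\nu+m}(\xi)$ and $F^*_{\nu+m}(\xi)$ are analytic. So are $F^\pm_{\nu+m}(\xi)$, provided that the denominator of $\alpha$ is prime to $p$.
\item[(ii)] If $\alpha=-1/p$ and $|\xi|<p^{p/(p-1)}$, then $F^\pm_{\nu+m}(\xi)$ and $\kappa_{\nu+m}$ are analytic.
\end{enumerate}
\end{lem}

\begin{proof}
Among $j$ consecutive integers, at least $\lfloor j/p^l\rfloor$ are divisible by $p^l$. Hence, on the disk $|m|\leq p^{-M}$, each of the polynomials $(-\nu-m)_j$ and $(\nu+m+1)_j$ has norm at most
\[ p^{\,M-(1-p^{-M})j/(p-1)}. \]
Moreover $|1/j!|\leq p^{j/(p-1)}$ and $|H_j|\leq j$. Put $\theta_M=p^{2p^{-M}/(p-1)}$, which tends to $1$ as $M\to\infty$.

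(i) Up to a common unit denominator, the factors of $(1\pm\alpha)_j$ are non-zero integers of size $O(j)$. At most $j/p^l+1$ of them are divisible by $p^l$. So $|1/(1\pm\alpha)_j|=O(j\,p^{j/(p-1)})$. The $j$-th term of each series therefore has norm $O\bigl(j(\theta_M|\xi|)^j\bigr)$, and the series converges when $M$ is large.

(ii) Now $|1/(1\pm\alpha)_j|=p^{-j}$. The $j$-th term has norm $O\bigl((\theta_M\,p^{-p/(p-1)}|\xi|)^j\bigr)$, and we conclude in the same way. As $m$ is even,
\[ \frac{\kappa_{\nu+m}}{\kappa_\nu}=\prod_{j=\nu+1}^{\nu+m}\frac{1-pj}{1+pj}
 =\exp\Bigl(-2\sum_{l\ \mathrm{odd}}\frac{p^l}{l}\sum_{j=\nu+1}^{\nu+m}j^l\Bigr). \]
The inner sum is a polynomial in $m$ without constant term. By the theorem of von Staudt, its coefficients have absolute value at most $p(l+1)$. So the argument of the exponential is analytic and vanishes at $m=0$.
\end{proof}

\section{Kisin modules on an annulus.}

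\begin{abst}
The restriction of a semistable representation to the Kummer tower is determined by one Frobenius matrix on one circle. If this matrix varies analytically, so does the restriction.
\end{abst}

\subsection{Review of Kisin's construction.}

\begin{para}\label{kisin}
Let $K/\Q_p$ be a finite totally ramified extension, $\pi$ a uniformizer, and $\Eis(u)$ its minimal polynomial. Assume that $E$ contains the roots of $\Eis$. Let $K_\infty$ be generated over $K$ by a compatible system of $p$-power roots of $\pi$, and let $G_\infty\subset G_K\subset G$ be the corresponding subgroups.

Let $\OO$ be the ring of analytic functions over $E$ on the disk $|u|<1$. Let $\varphi$ be the $E$-linear endomorphism with $\varphi(u)=u^p$, and put $\lambda=\prod_{j\geq0}\varphi^j(\Eis/\Eis(0))$.

Let $W$ be a semistable $E$-representation of $G_K$. Its module $D=D_{\mathrm{st}}(W)$ is an $E$-vector space with linear operators $\Phi$ (Frobenius) and $N$. It carries one filtration $\mathrm{Fil}_\varpi$ for each embedding of $K$, that is, for each root $\varpi$ of $\Eis$. Kisin attaches to $W$, functorially, a finite free $\OO$-module
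\[ \MM(W)\subset\OO[1/\lambda]\otimes D,\qquad \MM(W)[1/\lambda]=\OO[1/\lambda]\otimes D, \]
with the following properties \cite[\S\S1.2, 1.3 and 2.1.5]{Ki06}.

\begin{enumerate}
\item[(K1)] The map $\varphi\otimes\Phi$ induces an isomorphism $\varphi^*\MM(W)\to\MM(W)$ away from the roots of $\Eis$.
\item[(K2)] If $s$ is a local parameter at a root $\varpi$, the completed stalk of $\MM(W)$ at $\varpi$ is
\[ \exp\bigl(\pm\log(u/\varpi)N\bigr)\sum_i s^{-i}E[[s]]\otimes\mathrm{Fil}^i_\varpi, \]
where the sign depends only on conventions.
\item[(K3)] The module $\MM(W)$ has a basis in which the matrix of Frobenius is invertible over $\OO_E[[u]][1/\Eis]$. The \'etale $\varphi$-module defined by this matrix corresponds, under Fontaine's equivalence, to $W|_{G_\infty}$.
\end{enumerate}

Kisin works with contravariant functors and non-negative jumps. The statement above follows by duality and Tate twists, since $\MM$ is a tensor functor. The module of $\Q_p(-1)$ is $\lambda^{-1}\OO$, with Frobenius matrix $p\,\Eis/\Eis(0)$.
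\end{para}

\subsection{A criterion for analytic variation.}

\begin{para}
Fix $r\in|E^\times|$ with $|\pi|<r<|\pi|^{1/p}$, and put
\[ \Ann=\{r^p\leq|u|\leq r\},\qquad \Ci=\{|u|=r\}. \]
The zeros of $\lambda$ in $\Ann$ are the roots of $\Eis$. The map $u\mapsto u^p$ sends the outer circle $\Ci$ to the inner circle of $\Ann$.

Assume that $V|_{G_K}$ is semistable. All the representations $V_{m,c}|_{G_K}$ have the same $(D,\Phi,N)$. Write $\MM_{m,c}$ for their Kisin modules. After the choice of a basis of $D$, a basis of $\MM_{m,c}$ over $\Ann$ is a matrix $\Theta$ of meromorphic functions. Its \emph{Frobenius matrix} is $\Theta^{-1}\Phi\,\varphi(\Theta)$, an invertible matrix of analytic functions on $\Ci$.
\end{para}

\begin{pro}\label{criterion}
Suppose that, for the parameters near $(0,0)$, the modules $\MM_{m,c}$ have bases $\Theta_{m,c}$ over $\Ann$ whose Frobenius matrix $A_{m,c}$ is analytic, as a function with values in $GL_2(\OO(\Ci))$. Then $\tr V_{m,c}(g)$ is analytic for every $g\in G_\infty$.
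\end{pro}

\begin{proof}
Multiply all the $\Theta_{m,c}$ on the right by one element of $GL_2(\OO(\Ann))$. We may then assume that $\Theta_{0,0}$ is the basis of (K3). Let $A_0=A_{0,0}$, and write $A_{m,c}=(1+X)A_0$. Choose $\nu\geq1$ such that
\[ r^{(p-1)\nu}\,|A_0|\,|A_0^{-1}|<1, \]
the norms being taken on $\Ci$. Then choose $M$ such that $|X|<r^\nu$ in $M_2(\OO(\Ci)_M)$.

Write an element $Z\in M_2(\OO(\Ci)_M)$ as $Z_++Z_-$, where $Z_+$ collects the terms of degree $\geq\nu$ in $u$. One has $|Z_\pm|\leq|Z|$ and $|\varphi(Z_+)|\leq r^{(p-1)\nu}|Z_+|$. Therefore
\[ Z\longmapsto X+(1+X)A_0\,\varphi(Z_+)\,A_0^{-1}-Z_+Z_- \]
is a contraction of the ball $|Z|\leq|X|$. Its fixed point satisfies
\[ (1+X)A_0\,\varphi(1+Z_+)=(1+Z_+)(1+Z_-)A_0. \]
The matrix $1+Z_+$ is analytic and invertible on $|u|\leq r$. So $\Theta'=\Theta_{m,c}(1+Z_+)$ is again a basis over $\Ann$, and its Frobenius matrix is
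\[ A'=(1+Z_-)A_0. \]

Write $Z_-=\sum_{i<\nu}z_iu^i$. Then $|z_i|\leq|X|r^{-i}\leq|X|r^{-\nu}<1$. It follows that $A'$ is analytic and invertible on $r\leq|u|<1$. It is also invertible over the $p$-adic completion of $R((u))$, where
\[ R=\OO_E[[m/p^M,c/p^M]]. \]
By Fontaine's equivalence with coefficients in $R$ \cite[\S2.1]{De}, the matrix $A'$ defines a continuous representation $\mathbb W$ of $G_\infty$, free of rank two over $R$. Its formation commutes with specialization.

It remains to identify the specialization of $\mathbb W$ at a parameter with $|m|,|c|<p^{-M}$, or at $(0,\varepsilon)$. By (K1), $\Phi\varphi(\Theta')A'^{-1}$ is a basis of $\MM_{m,c}$ over $r\leq|u|\leq r^{1/p}$, and it agrees with $\Theta'$ on $\Ci$. Iterating, we extend $\Theta'$ to a basis over $r^p\leq|u|<1$ with Frobenius matrix $A'$.

Thus $A'$ and the matrix of (K3) define two \'etale $\varphi$-modules over the bounded Robba ring which become isomorphic over the Robba ring. This extension of scalars is fully faithful on \'etale $\varphi$-modules \cite[Theorem 1.6.5]{Ke}. So the two modules are isomorphic, compatibly with the action of $\varepsilon$ when it is present. The specialization of $\mathbb W$ is therefore $V_{m,c}|_{G_\infty}$.
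\end{proof}

\section{The Frobenius matrix.}

\begin{abst}
We check the hypothesis of \ref{criterion} in three cases. In the tame supercuspidal case, the discontinuous constants of the Legendre functions cancel between the two ends of the annulus. In the wild case, the modification takes place in small disks and these constants are analytic. In the special case they are absorbed by the $\LL$-invariant.
\end{abst}

\subsection{The Hodge lines of a supercuspidal representation.}

\begin{para}\label{setup}
Let $V$ be large and supercuspidal. Inertia acts on $D_{\mathrm{pst}}(V)$ through a finite group $J=\Gal(L/\Q_p^{\mathrm{ur}})$, faithfully, and $L$ is Galois over $\Q_p$. For a lift $\tau\in\Gal(L/\Q_p)$ of Frobenius, let $K=K_\tau$ be the fixed field of $\tau$. It is totally ramified over $\Q_p$, one has $K\Q_p^{\mathrm{ur}}=L$, and $V|_{G_K}$ is crystalline. There are finitely many $\tau$, and \emph{everything in \S\S4.1--4.3 holds for each of them}.

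One has $D_{\mathrm{pst}}(V)=\Q_p^{\mathrm{ur}}\otimes D$. For $E$ large enough, the Weil--Deligne representation is thus realized on $D$, with $\tau$ acting as $\Phi^{-1}$. So $J$ acts linearly on $D$, it is normalized by $\Phi$, and $J$ and $\Phi$ together act absolutely irreducibly.

The roots of $\Eis$ are the $g\pi$, $g\in J$. Let $\hl_c\subset D$ be the Hodge line of $V_{m,c}$ at the root $\pi$; it does not depend on $m$. Then
\begin{equation}\label{lines}
 \text{the Hodge line at the root } g\pi \text{ is } g^{-1}\hl_c.
\end{equation}
Indeed, an element $\sum a_i\otimes x_i$ of $D_{\mathrm{dR}}(V)\subset K\otimes D$ is fixed by inertia. This means that $\sum g(a_i)\,g(x_i)=\sum a_ix_i$ in $D$.
\end{para}

\begin{lem}\label{noteigen}
Let $J'\subset J$ be a commutative, non-scalar subgroup, normalized by $J$ and $\Phi$. Then none of the lines $g^{-1}\hl_0$ is an eigenline of $J'$.
\end{lem}

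\begin{proof}
The two eigenlines of $J'$ are permuted by $J$ and by $\Phi$. If one of the Hodge lines is an eigenline, all of them are. The involution $\diag(1,-1)$ then preserves all the filtrations, and commutes with $\Phi$ up to sign. It gives either a non-scalar endomorphism of $V|_{G_K}$, or an isomorphism of $V|_{G_K}$ with its unramified quadratic twist. Both are impossible, since $V$ is large.
\end{proof}

\subsection{The tame case.}

\begin{para}\label{tame}
Assume that wild inertia acts on $D$ by scalars. The character $\det|_J$ extends to a character of $G$ of finite order, and its part of $p$-power order has a square root, as $p$ is odd. After a twist we may therefore assume that wild inertia acts trivially.

Then $J$ is cyclic of order $e$ prime to $p$, and we choose $\pi$ with $\pi^e\in\Q_p$. By irreducibility, $J$ is not scalar and $\Phi$ exchanges its two eigenlines. So in a suitable basis $J$ is diagonal and $\Phi$ is \emph{antidiagonal}.

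By \ref{noteigen}, $\hl_c=(1:\mu(c))$, where $\mu$ is analytic and $\mu(0)\neq0$. By \eqref{lines}, there is an integer $a$, with $0<a<e$, such that the Hodge line at the root $\zeta\pi$ is $(1:\mu(c)\zeta^a)$ for every $\zeta\in\mu_e$. Put
\[ w=u/\pi,\qquad t=w^e,\qquad \alpha=-a/e. \]
At the root $\zeta\pi$, the function $s=t-1$ is a local parameter, and the formal series $w^at^\alpha$ is the constant $\zeta^a$. By (K2), the completed stalk of $\MM_{m,c}$ there is $\diag(1,\mu(c)w^a)\Lambda(h+m,m)$. By \ref{pade}(ii) and \ref{basis},
\[ \Theta_{m,c}=\diag(1,\mu(c)w^a)\,B_{n+m}\,\Delta \]
is a basis of $\MM_{m,c}$ over $\Ann$.
\end{para}

\begin{para}
Put $k_\nu=\kappa_{\nu+1}/\kappa_\nu=(\nu+1+\alpha)/(\nu+1-\alpha)$. By \ref{pade}(iii),
\[ B_\nu=\diag(1,\kappa_\nu)\,B_\nu^\infty=(-1)^\nu\diag(\kappa_\nu,1)\,B_\nu^0, \]
where
\[ B_\nu^\infty=\begin{pmatrix}F_\nu^-&F_{\nu+1}^-\\ F_\nu^+&k_\nu F_{\nu+1}^+\end{pmatrix}(z),\qquad
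 B_\nu^0=\begin{pmatrix}F_\nu^+&-k_\nu F_{\nu+1}^+\\ F_\nu^-&-F_{\nu+1}^-\end{pmatrix}(1-z). \]
On $\Ci$ one has $|t|>1$, hence $|z|<1$. On the inner circle one has $|t|<1$, hence $|1-z|<1$. By \ref{interp}(i), $B^\infty_{n+m}$ is analytic in the parameter on the first circle, and $B^0_{n+m}$ on the second.

No such statement is available for $\kappa_{n+m}$. But $\Phi$ is antidiagonal, so that
\[ \diag(1,\kappa)^{-1}\,\Phi\,\diag(\kappa,1)=\Phi \]
for every $\kappa\neq0$. Since $m$ is even, the Frobenius matrix is
\[ A_{m,c}=(-1)^n\bigl(\diag(1,\mu(c)w^a)B^\infty_{n+m}\Delta\bigr)^{-1}\,\Phi\;
 \varphi\bigl(\diag(1,\mu(c)w^a)B^0_{n+m}\Delta\bigr). \]
It is analytic, as required.
\end{para}

\subsection{The wild case.}

\begin{para}
Assume now that wild inertia does not act by scalars. Let
\[ J_i=\{g\in J\mid |g\pi-\pi|\leq|\pi|^{i+1}\} \]
be the ramification groups. They are normalized by $J$ and $\Phi$. Let $i\geq1$ be the largest index for which $J_i$ is not scalar. The reduction of $(g\pi-\pi)/\pi^{i+1}$ defines an injective homomorphism
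\[ \theta:J_i/J_{i+1}\longrightarrow\overline{\F}_p \]
(cf.\ \cite[IV, \S2]{Se}). So the image of $J_i$ in $PGL_2$ is an elementary abelian $p$-group. As $p$ is odd, it is cyclic of order $p$.

Hence $J_i$ is commutative, and we choose a basis of $D$ in which it is diagonal. The ratio of the first eigenvalue to the second is a surjective character $\psi:J_i\to\mu_p$, trivial on $J_{i+1}$.

Let $\gamma$ run through representatives of $J/J_i$. By \ref{noteigen}, $\gamma^{-1}\hl_c=(1:\mu_\gamma(c))$, where $\mu_\gamma$ is analytic and $\mu_\gamma(0)\neq0$. For $g\in J_i$, the Hodge line at the root $\gamma g\pi$ is $(1:\mu_\gamma(c)\psi(g))$, by \eqref{lines}.
\end{para}

\begin{lem}\label{disks}
There are pairwise disjoint closed disks $\Di_\gamma$ contained in the circle $|u|=|\pi|$, such that the roots of $\Eis$ in $\Di_\gamma$ are the $\gamma g\pi$, $g\in J_i$. On each of them there is an invertible analytic function $w$ such that:
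\begin{enumerate}
\item[(i)] $w(\gamma g\pi)=\psi(g)$, and the zeros of $w^p-1$ are exactly these roots, and are simple;
\item[(ii)] $|w^p-1|$ is constant and $>p^{-p/(p-1)}$ on the boundary circle $\Ci_\gamma$ of $\Di_\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
Use the coordinate $x=(u-\gamma\pi)/(\gamma\pi)^{i+1}$. The root $\gamma g\pi$ has an integral coordinate $x_g$, with reduction $\theta(g)$, because $\gamma$ acts trivially on the residue field. Fix a primitive $p$-th root of unity $\zeta$. For $0\leq a<p$, put
\[ Z_a(x)=\prod_{\psi(g)=\zeta^a}(x-x_g), \]
a monic polynomial of degree $d=|J_i|/p$.

The reduction $\bar Z_0$ is the $|J_{i+1}|$-th power of the polynomial whose roots form the group $\theta(\ker\psi)$. So it is an additive polynomial, and $\bar Z_a=\bar Z_0-ab$ for some constant $b\neq0$. In particular the $Z_a$ are pairwise comaximal in $\OO_E[x]$. There is thus a unique $v\in\OO_E[x]$ of degree $<pd$ such that
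\[ v\equiv v_a:=\frac{\zeta^a-1}{\zeta-1}\pmod{Z_a}\qquad(0\leq a<p). \]
The reduction of $v_a$ is $a$. By uniqueness over the residue field, $\bar v=\bar Z_0/b$, which has degree $d$.

Take $\varrho>1$ in $|E^\times|$, close to $1$, and let $\Di_\gamma=\{|x|\leq\varrho\}$ and $\Ci_\gamma=\{|x|=\varrho\}$. If $\varrho<|\pi|^{-1}$, these disks lie in $|u|=|\pi|$, are disjoint, and contain the right roots. For $\varrho$ close enough to $1$, the term of degree $d$ strictly dominates in each $v-v_a$ on $\Ci_\gamma$. So $v-v_a$ has absolute value $\varrho^d$ there. It has exactly $d$ zeros in $\Di_\gamma$, and they are those of $Z_a$.

Put $w=1+(\zeta-1)v$. It is invertible as soon as $|\zeta-1|\varrho^d<1$. Finally
\[ w^p-1=(\zeta-1)^p\prod_a(v-v_a), \]
and $|\zeta-1|^p=p^{-p/(p-1)}$. This gives (i) and (ii).
\end{proof}

\begin{para}
On $\Di_\gamma$, put $t=w^p$ and $\alpha=-1/p$. At the root $\gamma g\pi$, the function $s=t-1$ is a local parameter, and the formal series $wt^\alpha$ is the constant $\psi(g)$. As in \ref{tame}, it follows that
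\[ \Theta^\gamma_{m,c}=\diag(1,\mu_\gamma(c)w)\,B_{n+m}\,\Delta \]
is a basis of $\MM_{m,c}$ over $\Di_\gamma$. On $\Ci_\gamma$ one has $|z|<p^{p/(p-1)}$. By \ref{interp}(ii), the restriction of $\Theta^\gamma_{m,c}$ to $\Ci_\gamma$ is analytic in the parameter.

We now glue these bases. Let $\Omega$ be the complement in $\Ann$ of the open disks $|x|<\varrho$. The affinoids $\Omega$ and $\Di_\gamma$ cover $\Ann$, and $\Omega\cap\Di_\gamma=\Ci_\gamma$. Over $\Omega$, all the $\MM_{m,c}$ are equal to $\OO(\Omega)\otimes D$.

Let $\Theta_0$ be a basis of $\MM_{0,0}$ over $\Ann$, with Frobenius matrix $A_0$. Then $\Theta^\gamma_{m,c}(\Theta^\gamma_{0,0})^{-1}\Theta_0$ is a basis of $\MM_{m,c}$ over $\Di_\gamma$. On $\Ci_\gamma$, write it as $\Theta_0(1+X_\gamma)$. The matrix $X_\gamma$ is analytic and vanishes at $(0,0)$.

By Tate's acyclicity theorem, the difference map
\[ \OO(\Omega)\oplus\prod_\gamma\OO(\Di_\gamma)\longrightarrow\prod_\gamma\OO(\Ci_\gamma) \]
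is surjective. It has a continuous $E$-linear section $\sigma$, since $E$ is discretely valued. For $M$ large, the equation
\[ (Y,(Y_\gamma))=\sigma\bigl((X_\gamma+X_\gamma Y_\gamma)_\gamma\bigr) \]
is a fixed point equation for a contraction. It has a solution of norm $<1$, with $Y\in M_2(\OO(\Omega)_M)$ and $Y_\gamma\in M_2(\OO(\Di_\gamma)_M)$. This solution satisfies
\[ 1+Y=(1+X_\gamma)(1+Y_\gamma)\quad\text{on }\Ci_\gamma. \]
Hence $\Theta_0(1+Y)$ extends from $\Omega$ to a basis of $\MM_{m,c}$ over $\Ann$. Its Frobenius matrix $(1+Y)^{-1}A_0\,\varphi(1+Y)$ is analytic, as required.
\end{para}

\subsection{The special case.}

\begin{para}\label{special}
Let $V$ be semistable and special. Take $K=\Q_p$, $\pi=p$ and $t=u/p$. Put
\[ U(x)=\begin{pmatrix}1&0\\x&1\end{pmatrix}. \]
We fix the sign in \ref{change}(b) so that the exponential in (K2) is $U(\log t)$. The completed stalk of $\MM_{m,c}$ at $u=p$ is then $U(\LL_{m,c})\Lambda(h+m,m)$, with $y=\log t$. So
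\[ \Theta_{m,c}=U(\LL_{m,c})\,B_{n+m}\,\Delta \]
is a basis over $\Ann$. By \ref{pade}(iii),
\[ B_\nu=U(2H_\nu)\,B_\nu^\infty=(-1)^\nu\,U(-2H_\nu)\,B_\nu^0, \]
where
\[ B_\nu^\infty(z)=\begin{pmatrix}F_\nu&F_{\nu+1}\\ -2F^*_\nu&\frac{2}{\nu+1}F_{\nu+1}-2F^*_{\nu+1}\end{pmatrix}(z),\qquad
 B^0_\nu(z)=\diag(1,-1)\,B_\nu^\infty(1-z)\,\diag(1,-1). \]
By \ref{interp}(i), $B^\infty_{n+m}$ is analytic on $\Ci$, and $B^0_{n+m}$ is analytic on the inner circle. Since $\Phi=\diag(p\beta,\beta)$, one has $\Phi\,U(x)=U(x/p)\,\Phi$. The Frobenius matrix is therefore
\[ A_{m,c}=(-1)^n(B^\infty_{n+m}\Delta)^{-1}\,U(\xi_{m,c})\,\Phi\;\varphi(B^0_{n+m}\Delta), \]
with
\[ \xi_{m,c}=-(\LL_{m,c}+2H_{n+m})+\frac{\LL_{m,c}-2H_{n+m}}{p}
 =\frac{1-p}{p}\Bigl(\LL_{m,c}+2\,\frac{p+1}{p-1}\,H_{n+m}\Bigr). \]
By \eqref{Lmc}, $\xi_{m,c}$ is an affine function of $c$, independent of $m$. So $A_{m,c}$ is analytic.
\end{para}

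\section{From the Kummer tower to $\Q_p$.}

\begin{abst}
Near a large representation, three traces of elements of $G_\infty$ are coordinates on the deformation space. This proves Theorem \ref{local}.
\end{abst}

\subsection{Rigidity.}

By Sections 3 and 4, $\tr V_{m,c}(g)$ is analytic for $g\in G_\infty$. This holds for $K=\Q_p$ in the special case, and for each $K=K_\tau$ in the supercuspidal case.

\begin{lem}\label{rigid}
Let $V$ be large.
\begin{enumerate}
\item[(i)] Let $V'$ be a two-dimensional representation of $G$ with the same determinant as $V$, and the same trace on $G_\infty$. Then $V'\cong V\otimes\chi$ for a unique character $\chi$, and $\chi$ is trivial on $G_K$.
\item[(ii)] The restriction $H^1(G,\ad^0V)\to H^1(G_\infty,\ad^0V)$ is injective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G'\subset G_\infty$ be the subgroup fixing the Galois closure of $K_\infty$ over $\Q_p$. It is normal in $G$, with solvable quotient. As $SL_2$ is perfect, the Zariski closure of the image of $G'$ still contains $SL_2$. In particular $\ad^0V$ has no $G'$-invariants, and (ii) follows by inflation--restriction.

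In (i), $V$ and $V'$ are isomorphic on $G_\infty$. The space $\Hom_{G'}(V,V')$ is a line, on which $G$ acts by a character $\chi$ trivial on $G_\infty$. Thus $V'\cong V\otimes\chi$. The character is unique because a large representation has no self-twist, and $\chi^2=1$ by the determinants. As $K_\infty$ is a union of extensions of $K$ of odd degree, $\chi$ is trivial on $G_K$.
\end{proof}

\subsection{Proof of Theorem \ref{local}.}

\begin{para}\label{coords}
Let $\mathfrak X$ be the rigid space over $E$ of continuous two-dimensional pseudocharacters of $G$ with determinant $\det V$ \cite{Ch}. The set $\mathfrak X(E)$ is compact. The completed local ring at the point $[V]$ is the universal deformation ring of $V$ with fixed determinant.

Since $V$ is large, $H^0$ and $H^2$ of $\ad^0V$ vanish (the latter by Tate duality). So $\mathfrak X$ is smooth of dimension $3$ at $[V]$.

Fix one of the fields $K$. A first-order deformation of $V$ whose trace is constant on $G_\infty$ is trivial on $G_\infty$ \cite{Ca94}, hence trivial by \ref{rigid}(ii). We can therefore find $g_1,g_2,g_3\in G_\infty$ whose traces define a map
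\[ \mathbf t:\mathfrak X\longrightarrow\mathbb A^3 \]
which is \'etale at $[V]$. It induces an isomorphism from an affinoid neighborhood $\mathfrak U$ of $[V]$ onto a polydisk.
\end{para}

\begin{para}
\emph{The point $[V_{m,c}]$ tends to $[V]$ in $\mathfrak X(E)$ as the parameter tends to $(0,0)$.} By compactness, it suffices to identify an arbitrary limit point $[V']$. Its trace agrees with that of $V$ on $G_\infty$, for each of our fields $K$. By \ref{rigid}(i), $V'\cong V\otimes\chi$, where $\chi$ is trivial on each $G_K$.

In the special case $K=\Q_p$, so $\chi=1$. In the supercuspidal case, $\chi$ factors through $\Gal(L/\Q_p)$ and kills every lift $\tau$ of Frobenius. These lifts generate the group topologically, so again $\chi=1$.
\end{para}

\begin{para}\label{iota}
The three functions $\tr V_{m,c}(g_i)$ are analytic. They define a morphism $\mathbf t'$ from the polydisk $S=\{|m|,|c|\leq p^{-M}\}$ to $\mathbb A^3$. Take $M$ so large that $\mathbf t'(S)\subset\mathbf t(\mathfrak U)$, and that $[V_{m,c}]\in\mathfrak U$ for all parameters in $S$. Put
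\[ \iota=(\mathbf t|_{\mathfrak U})^{-1}\circ\mathbf t':S\longrightarrow\mathfrak X. \]
For a parameter in $S$, the points $\iota(m,c)$ and $[V_{m,c}]$ of $\mathfrak U$ have the same image under $\mathbf t$, so they are equal. The same argument applies to the $E[\varepsilon]$-valued point $(0,\varepsilon)$. The pull-back by $\iota$ of the universal pseudocharacter is the required $T$. \qed
\end{para}

\section{Modular forms.}

\begin{abst}
The global deformation space is a surface, and so is the local family; both map to the threefold $\mathfrak X$. Their intersection is a curve, \'etale over the line of weights, whose integral points are modular.
\end{abst}

\subsection{Construction of the family.}

\begin{para}\label{inputs}
We use three global results.

\begin{enumerate}
\item[(G1)] \emph{Local--global compatibility} \cite{Ca86,Sa}. At every prime, including $p$, the Frobenius-semisimplified Weil--Deligne representation of $\rho_f$ corresponds to the local component of $f$. In particular it is generic: it has no non-zero morphism to its Tate twist.
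\item[(G2)] \emph{The adjoint Selmer group} (Newton--Thorne \cite[Introduction and \S1]{NT}). If $f$ has weight $\geq2$ and no complex multiplication, then $H^1_f(\Q,\ad\rho_f)=0$. By genericity, this says that a first-order deformation of $\rho_f$ which is finitely ramified and de Rham at $p$ is trivial.
\item[(G3)] \emph{The Fontaine--Mazur conjecture} (Pan \cite[Theorem 1.0.4]{Pa}, completed for $p=3$ in \cite[Theorem 1.0.2]{Zh}). Let $\rho$ be a continuous, irreducible, odd, finitely ramified representation of $\Gal(\overline{\Q}/\Q)$ in $GL_2(\overline{\Q}_p)$, which is de Rham at $p$ with distinct weights. Then $\rho$ comes from a cuspidal eigenform, up to twist.
\end{enumerate}
\end{para}

\begin{para}\label{curve}
Let $f$ be as in Theorem \ref{global}, and put $V=\rho_f|_G$, $h=k-1$. By (G1) and \ref{change}, $V$ is large, and it is supercuspidal or special. In particular $f$ has no complex multiplication. Let $\iota:S\to\mathfrak U\subset\mathfrak X$ be as in \ref{iota}.

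Let $\Sigma$ consist of $p$ and the primes dividing the level. Let $\mathfrak Y$ be the rigid space of two-dimensional pseudocharacters of $G_{\Q,\Sigma}$ with determinant $\det\rho_f$. Its completed local ring at $[\rho_f]$ is the universal deformation ring with fixed determinant. Since $\rho_f$ is odd, Tate's Euler characteristic formula gives
\[ \dim_{[\rho_f]}\mathfrak Y\geq h^1(G_{\Q,\Sigma},\ad^0\rho_f)-h^2(G_{\Q,\Sigma},\ad^0\rho_f)=2. \]
Consider the fiber product
\[ \mathfrak Z=\mathfrak Y\times_{\mathfrak X}S \]
and its point $o=([\rho_f],(0,0))$. As $\mathfrak U$ is a polydisk of dimension $3$, the space $\mathfrak Z$ is defined near $o$ by three equations in $\mathfrak Y\times S$. So its dimension at $o$ is at least $2+2-3=1$.
\end{para}

\begin{lem}\label{etale}
The function $m$ is a local coordinate on $\mathfrak Z$ at $o$.
\end{lem}

\begin{proof}
A tangent vector at $o$ on which $dm$ vanishes is a pair $(\xi,c')$, with $\xi\in H^1(G_{\Q,\Sigma},\ad^0\rho_f)$ and $c'\in E$. By Theorem \ref{local}, the restriction of $\xi$ to $G$ is $c'$ times the class of $V_{0,\varepsilon}$. This class is de Rham, so $\xi=0$ by (G2). It is non-zero by \ref{change}, so $c'=0$.

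Thus $m$ generates the maximal ideal of the completed local ring at $o$. This ring has dimension $\geq1$, so it is $E[[m]]$.
\end{proof}

\begin{para}\emph{Proof of Theorems \ref{global} and \ref{Linv}.}
By \ref{etale}, the map $m$ has a section through $o$ over a disk $|m|\leq p^{-M}$. This section consists of a pseudocharacter of $G_{\Q,\Sigma}$ with values in $E\langle m/p^M\rangle$, and of an analytic function $c(m)$ with $c(0)=0$. At $m=0$ the pseudocharacter is the trace of an absolutely irreducible representation over $E$. After increasing $M$, it is therefore the trace of a continuous representation $\brho$ over $E\langle m/p^M\rangle$ (cf.\ \cite{Ro} and \cite[\S4.3]{BC}).

Let $m\geq0$ be divisible by $2p^M$. By Theorem \ref{local}, $\brho_m|_G$ has the same trace as the absolutely irreducible representation $V_{m,c(m)}$. Hence
\begin{equation}\label{localiso}
 \brho_m|_G\cong V_{m,c(m)}.
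\end{equation}
So $\brho_m(-m)$ is irreducible, odd, unramified outside $\Sigma$, and de Rham with weights $\{0,k+2m-1\}$. By (G3) it is $\rho_{f_m}$, for a newform $f_m$ of weight $k+2m$. This proves (i).

The determinant shows that $f_m$ has the character of $f$. The Weil--Deligne representation of $V_{m,c}$ is that of $V$, so $\pi_{f_m,p}\cong\pi_{f,p}$ by (G1). For each of the three quadratic extensions of $\Q_p$, some element of $G$ acting non-trivially on it has non-zero trace on $V$. For $M$ large the same holds for $\brho_m$. So $\brho_m|_G$ is not induced, and $f_m$ has no complex multiplication.

Now let $\ell\neq p$ be a prime. By Grothendieck's monodromy theorem in families \cite[\S7.8]{BC}, $\brho$ has at $\ell$ a Weil--Deligne representation $(\mathbf r,\mathbf N)$ over $E\langle m/p^M\rangle$. The restriction of $\mathbf r$ to inertia has finite image, so its isomorphism class is constant. If $\mathbf N$ is non-zero at $m=0$, it vanishes nowhere after increasing $M$. If $\mathbf N$ vanishes at $m=0$, it vanishes identically. Otherwise, dividing it by a power of $m$ and specializing at $0$ would give a non-zero morphism from $\mathbf r_0$ to its Tate twist, contrary to (G1).

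It follows that the conductor at $\ell$ is constant, which completes the proof of (ii). It also follows that the inertia invariants of $\brho$ form a direct summand whose formation commutes with specialization. So the Euler factor of $\brho_m$ at $\ell$ is analytic in $m$. The twist by $-m$ multiplies the eigenvalues of Frobenius by $\ell^m$, and this gives (iii).

Finally, in case (b), \eqref{localiso} and \eqref{Lmc} give
\[ \LL(f_m)+2\,\frac{p+1}{p-1}\,H_{n+m}=\LL(f)+2\,\frac{p+1}{p-1}\,H_n+c(m). \]
This is Theorem \ref{Linv}. \qed
\end{para}

\subsection{Examples.}

\begin{exa}
Let $p\equiv5\pmod6$, and let $f$ be the newform of weight $2$ attached to the elliptic curve
\[ y^2=x^3+px+p. \]
We check that $f$ satisfies hypothesis (a) of Theorem \ref{global}.

The discriminant has valuation $2$ at $p$. Over $\Q_p(p^{1/6})$ the curve becomes $Y^2=X^3+p^{1/3}X+1$, which has good supersingular reduction. Inertia acts on the Weil--Deligne representation by two inverse characters of order $6$, and Frobenius exchanges them. So $\pi_{f,p}$ is supercuspidal.

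The projective image of this Weil--Deligne representation is dihedral of order $6$, and its only subgroup of index $2$ is the image of inertia. If $\rho_f|_G$ were induced, it would therefore be induced from the unramified quadratic extension, and inertia would have commutative image.

The Hasse invariant has simple zeros, so its valuation on this model is $1/3$. By the Newton polygon of multiplication by $p$ in the formal group \cite[Chapter 3]{Ka}, there are points of order $p$ whose parameter has valuation $1/(3p(p-1))$. So the image of inertia in $GL_2(\F_p)$ contains an element of order $p$. If this image were commutative, all its determinants would be squares. This is absurd, since the determinant is the cyclotomic character.

Thus $f$ lies in an analytic family of newforms of weights $2+2m$, all of the same level, all supercuspidal at $p$, and none with complex multiplication.
\end{exa}

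\begin{exa}
Let $p\geq5$, and let $f$ be as in case (b). For $j$ large, $H_{n+2p^j}$ is congruent to $\frac32p^{-j}$ modulo $p^{1-j}\Z_p$. By Theorem \ref{Linv},
\[ \ord_p\LL(f_{2p^j})=-j. \]
So the Hecke eigenvalues away from $p$ of the forms $f_{2(p-1)p^j}$ converge to those of $f$, while along the sequence $f_{2p^j}$ of the same family the $\LL$-invariants tend to infinity.
\end{exa}

\end{document}
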